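\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\del}{\partial}
\newcommand{\calV}{\mathcal V}
\newcommand{\calP}{\mathcal P}
\newcommand{\calO}{\mathcal O}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The ends of immersed constant mean curvature surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A properly embedded annular end of constant mean curvature one in $\R^3$ is cylindrically bounded and converges to a Delaunay unduloid, by theorems of Meeks and of Korevaar, Kusner and Solomon. We prove the corresponding structure theorem for immersed ends. Suppose that a complete annular end has bounded curvature and subquadratic area growth, or else that it is proper and has uniformly linear area growth. Then it is cylindrically bounded, and for every prescribed exponential rate there is a complete cylinder of finite type to which it converges at that rate. We also show that the properly immersed, cylindrically bounded constant mean curvature cylinders with bounded area per unit length are exactly the proper cylinders of finite type. This solves, in genus zero and under that area bound, a problem of Mazzeo and Pacard. An example shows that the area bound cannot be weakened to linear growth on average.
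\end{abstract}

\maketitle

\section{Introduction}

In 1989, Korevaar, Kusner and Solomon \cite{KKS} proved that every properly embedded annular end of constant mean curvature one (CMC for short) in $\R^3$ converges exponentially to a Delaunay unduloid. They also proved that unduloids are the only properly embedded CMC surfaces of finite topology with two ends. Their starting point was the theorem of Meeks \cite{Mee} that such an end is cylindrically bounded, i.e.\ stays within a bounded distance of a line. The moduli space theory of embedded CMC surfaces \cite{KMP} rests on these results.

For immersed surfaces there are many more possible models. Besides the nodoids and the cyclic covers of CMC tori, there are the bubbletons \cite{SW} and the cylinders which Mazzeo and Pacard \cite{MP} found bifurcating from the nodoids. The paper \cite{MP} asks how the structure theory survives the loss of embeddedness, and ends with the problem of characterizing all immersed cylindrically bounded CMC surfaces with two ends. The methods of \cite{Mee}, \cite{KKS} do not apply. Alexandrov reflection is unavailable, and the force and torque of a complete immersed cylinder may both vanish \cite{HSS}.

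All the models just listed are of \emph{finite type} in the sense of Pinkall and Sterling \cite{PS}: they come from orbits of a finite dimensional integrable system, cf.\ also \cite{Bob}. Two earlier results are close to ours. Hauswirth, Kilian and Schmidt \cite{HKS1}, \cite{HKS2}, using a lemma of Meeks, P\'erez and Ros \cite{MPR}, showed that a complete cylinder with bounded curvature and constant Hopf differential is of finite type. That argument needs the whole cylinder, and a single end is in general not of finite type. Kilian, Rossman and Schmitt \cite{KRS} showed that an end whose Weierstrass potential is a holomorphic perturbation of a Delaunay potential is asymptotic to a Delaunay surface. There the model is part of the hypothesis.

In this paper we show that cylinders of finite type are to immersed ends what unduloids are to embedded ones. We assume nothing about the conformal type, the Hopf differential or the position of the end.

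\medskip

Our statements use the following terminology.

\begin{definition}
An \emph{annular end} is a complete CMC immersion $f:E\to\R^3$ with $E\cong[0,\infty)\times S^1$. We consider two conditions on it.
\begin{itemize}
\item[(A)] The second fundamental form $A$ is bounded, and
\[
\Area\{p\in E:\dist_E(p,\del E)\le R\}=o(R^2).
\]
\item[(B)] The map $f$ is proper, and
\[
\sup_R\,\Area\{p\in E: R\le |f(p)|\le R+1\}<\infty .
\]
\end{itemize}
\end{definition}

Condition (B) involves no curvature bound. For a proper cylindrically bounded end, it says that the area per unit length is bounded. Properly embedded ends satisfy both conditions by \cite{KKS}. For $\ell>0$ we write $Z=\C/i\ell\Z$, with coordinate $z=x+iy$, and $Z_+=\{x\ge0\}\subset Z$. Finite type cylinders are defined in \S\ref{ss:pkf}.

Our first main result describes all such ends.

\begin{theorem}\label{th:ends}
Let $f$ be an annular end which satisfies (A) or (B). Then for some $\ell>0$ a subend has a conformal parametrization by $Z_+$, with constant nonzero Hopf differential and bounded conformal factor, such that the following hold.
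\begin{enumerate}
\item[(i)] For every $\mu>0$ there is a complete CMC cylinder of finite type $f_\mu:Z\to\R^3$ such that $f-f_\mu$ and all of its derivatives are $\calO(e^{-\mu x})$ as $x\to\infty$.
\item[(ii)] There is a vector $b\in\R^3$ such that $f=x\,b+\calO(1)$. In particular the end is cylindrically bounded, and it is either bounded or proper.
\end{enumerate}
\end{theorem}

It follows that (B) holds if and only if (A) holds and $f$ is proper. An end which is asymptotic to a finite type cylinder as in (i) satisfies (A), so the theorem characterizes these ends. The second result concerns surfaces with two ends.

\begin{theorem}\label{th:cyl}
A complete CMC immersion of $\R\times S^1$ is of finite type if and only if each of its ends satisfies (A) or (B). In particular, the properly immersed, cylindrically bounded CMC cylinders with bounded area per unit length are exactly the finite type cylinders with $b\neq0$.
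\end{theorem}

Thus these surfaces are parametrized by the solutions of the closing conditions (\ref{eq:closing}) below, which form a countable union of finite dimensional real analytic sets. For other topological types we obtain:

\begin{corollary}\label{co:top}
Let $\Sigma$ be a complete immersed CMC surface of finite genus $g$ with $k\ge1$ ends, each satisfying (A) or (B). Then $\Sigma$ is conformally a compact surface with $k$ punctures, it lies within a bounded distance of $k$ rays, and it has exactly $4g-4+2k$ umbilics, counted with multiplicity. In particular, $\Sigma$ is not a plane.
\end{corollary}

Two-ended surfaces of positive genus exist \cite{PR}. They have umbilics, so they are not of finite type, and for them it is Theorem~\ref{th:ends} which applies.

The hypotheses are sharp. The universal cover of the round cylinder shows that $o(R^2)$ cannot be replaced by $\calO(R^2)$ in (A). The next result shows that neither the curvature bound in (A) nor the uniformity in (B) can be dropped.

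\begin{proposition}\label{pr:example}
There is a properly immersed, cylindrically bounded CMC cylinder with $\Area\{|f|\le R\}=\calO(R)$ and unbounded curvature.
\end{proposition}

Cylinders with infinitely many bubbles go back to Sterling and Wente \cite{SW}. The point here is to control their position and area.

\medskip

The proof of Theorem~\ref{th:ends} has three parts. In \S\ref{s:factor} we show that the end is given by a bounded solution of the sinh-Gordon equation on $Z_+$. In \S\ref{s:jacobi} we find a combination of the Jacobi fields of Pinkall and Sterling which decays like $e^{-\mu x}$. This makes the end an approximate orbit of a finite dimensional system. In \S\ref{s:shadow} we shadow it by a true orbit. The difficulty is that both the dimension of the system and the rate at which its orbits separate increase with $\mu$. We show that if the dimension is chosen to be minimal, then the separation rate is strictly less than $\mu$.

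\section{Isothermal parametrization of finite type cylinders}

\subsection{The frame}
Let $f$ be a conformal CMC immersion with metric $e^{2u}|dz|^2$ and normal $N$. Its Hopf differential $Q=q\,dz^2$, where $q=2\langle f_{zz},N\rangle$, is holomorphic, and
\begin{equation}\label{eq:gauss}
\Delta u+e^{2u}-|q|^2e^{-2u}=0,\qquad K=1-|q|^2e^{-4u},\qquad |A|^2=4-2K .
\end{equation}
If $q$ is a constant of modulus one, this is the sinh-Gordon equation
\begin{equation}\label{eq:sg}
\Delta u+2\sinh 2u=0 .
\end{equation}
Set
\[
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J=J(u)=\begin{pmatrix}0&e^u\\ e^{-u}&0\end{pmatrix},
\]
and for $\lambda\in\C^*$ define $\alpha=U\,dz+V\,d\bar z$ by
\[
U=\tfrac12\left(u_z\sigma+\lambda^{-1}J\right),\qquad V=-\tfrac12\left(u_{\bar z}\sigma+\lambda J^T\right).
\]
Equation (\ref{eq:sg}) says that $d+\alpha$ is flat. We write $\nabla\xi=d\xi+[\alpha,\xi]$ and $\xi^\dagger(\lambda)=\xi(1/\bar\lambda)^*$. The \emph{frame} $F(z,\lambda)$ is the solution on $\C$ of $dF=F\alpha$, $F(0)=I$. It is holomorphic in $\lambda\in\C^*$, and satisfies $F^\dagger=F^{-1}$ and $F(-\lambda)=\sigma F(\lambda)\sigma$.

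Identify $\R^3$ with $\mathfrak{su}(2)$, with $|X|^2=\det X$, and let a prime denote $i\lambda\del_\lambda$. Choose $\lambda_*$ with $q=-\lambda_*^{-2}$. Then, up to an isometry, $f$ is given by the Sym--Bobenko formula \cite{Bob}: at $\lambda=\lambda_*$,
\begin{equation}\label{eq:sym}
\begin{gathered}
f=-F'F^{-1}-\tfrac12N,\qquad N=F\,i\sigma F^{-1},\\
df=ie^uF\begin{pmatrix}0&\lambda^{-1}dz\\ \lambda\,d\bar z&0\end{pmatrix}F^{-1}.
\end{gathered}
\end{equation}

\subsection{Polynomial Killing fields}\label{ss:pkf}
We recall the construction of \cite{PS}, \cite{BFPP} in our notation. Let $\calV_d$ be the real vector space of Laurent polynomials $\xi=\sum_{|j|\le d}\xi_j\lambda^j$, with $\xi_j\in\mathfrak{sl}_2(\C)$, such that $\xi^\dagger=-\xi$ and $\xi_j$ is off-diagonal for $j\equiv d\pmod 2$ and diagonal otherwise. For $d\ge1$, let $\calP_d\subset\calV_d$ be the submanifold on which
\[
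\xi_{-d}=\gamma J(v),\qquad \gamma\in\C^*,\quad v\in\R .
\]
On $\calP_d$ write $\xi_{1-d}=2\gamma p\,\sigma$, and set $U(\xi)=\frac12(p\sigma+\lambda^{-1}J(v))$ and $V(\xi)=-U(\xi)^\dagger$. Consider the system
\begin{equation}\label{eq:lax}
\xi_z=[\xi,U(\xi)],\qquad \xi_{\bar z}=[\xi,V(\xi)] .
\end{equation}
Its two lowest coefficients give $d\gamma=0$, $dv=p\,dz+\bar p\,d\bar z$ and $p_{\bar z}=-\frac12\sinh 2v$. Hence the corresponding two real vector fields are tangent to $\calP_d$ and commute. They preserve $\gamma$ and $\det\xi$. Since $\det\xi=|\xi|^2$ on $|\lambda|=1$, each orbit is relatively compact in $\calP_d$.

We thus have an action $\Phi_z$ of $\C$ on $\calP_d$. For each $\xi^0\in\calP_d$, the function $u(z)=v(\Phi_z\xi^0)$ is a bounded solution of (\ref{eq:sg}), and $\xi=\Phi_z\xi^0$ satisfies $\nabla\xi=0$, i.e.\ $\xi=F^{-1}\xi^0F$. The immersion (\ref{eq:sym}) and the field $\xi$ both descend to $Z$ exactly when
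\begin{equation}\label{eq:closing}
\Phi_{i\ell}\,\xi^0=\xi^0,\qquad F(i\ell,\lambda_*)=\pm I,\qquad F'(i\ell,\lambda_*)=0 .
\end{equation}
A \emph{cylinder of finite type} is any immersion congruent to one of these. We allow $\det\xi$ to have multiple zeros. Since $u$ is bounded, such a cylinder is complete and its ends satisfy (A).

\subsection{The drift vector}
Cylindrical boundedness of finite type surfaces is proved in \cite[Theorem~6.3]{PS}. We need the following more precise form.

\begin{proposition}\label{pr:drift}
If $f$ is a cylinder of finite type, then $f=x\,b+\calO(1)$ on $Z$ for some $b\in\R^3$.
\end{proposition}

\begin{proof}
If $\xi(\lambda_*)$ vanishes at one point, it vanishes everywhere, and we divide $\xi$ by $i(\lambda/\lambda_*-\lambda_*/\lambda)$. After finitely many steps we have a bounded parallel field $\xi$ in some $\calV_d$, $d\ge0$, with $\xi_{-d}=\gamma J$ and $\xi(\lambda_*)\ne0$. Let $e$ be the unit vector in the direction of $\xi^0(\lambda_*)$. Differentiating $F\xi F^{-1}=\xi^0$ in $\lambda$ shows that $[F'F^{-1},e]$ is bounded at $\lambda_*$. So $f$ stays within a bounded distance of $\R e$, and it remains to study $\langle f,e\rangle$.

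Let $\mathcal S$ be the compact Riemann surface of the algebraic function $\nu=\sqrt{-\det\xi}$, and let $P_*$ be the point over $\lambda_*$ with $\nu=i|\xi(\lambda_*)|$. The map $\lambda$ is unbranched at $P_*$ and over $0$ and $\infty$. The $\nu$-eigenline of $\xi(z)$ defines a holomorphic map $L_z:\mathcal S\to\C\mathbb P^1$. Its degree is bounded independently of $z$, and so are its derivatives near $P_*$. Over $\C^*$ define
\[
\varphi_z(P)=\log\frac{|F(z,\lambda)^{-1}\psi|}{|\psi|},\qquad 0\ne\psi\in L_0(P).
\]
Since $F^{-1}L_0=L_z$, the Laplacian of $\varphi_z$ on $\mathcal S$ is a fixed multiple of $L_z^*\omega_{FS}-L_0^*\omega_{FS}$, where $\omega_{FS}$ is the Fubini--Study form.

At a point over $\lambda=0$, the line $L_z$ is the $\pm1$ eigenline of $J$, with a sign independent of $z$. As $d(F^{-1}\psi)=-\alpha F^{-1}\psi$, the function $\varphi_z\pm\frac12\Re(z/\lambda)$ is bounded near this point for each fixed $z$. The same holds over $\infty$, with $\bar z\lambda$ in place of $z/\lambda$. Let $H_z$ be the harmonic function on $\mathcal S$ with these singularities and with $H_z(P_*)=0$. It is $\R$-linear in $z$. The Laplacian of $\varphi_z-H_z$ has uniformly bounded mass on $\mathcal S$ and uniformly bounded density near $P_*$. By Green's formula, $d(\varphi_z-H_z)(P_*)$ is bounded independently of $z$.

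Finally, put $\lambda=\lambda_*e^s$. Since $F$ is unitary at $s=0$, we have there
\[
\del_s\varphi_z=\frac{\psi^*\,iF'F^{-1}\psi}{|\psi|^2}=-\langle F'F^{-1},e\rangle=\langle f+\tfrac12N,e\rangle .
\]
Hence $\langle f,e\rangle$ differs from a linear function of $z$ by a bounded amount. By periodicity, this linear function does not depend on $y$.
\end{proof}

\section{The conformal factor of an end}\label{s:factor}

The goal of this section is the following reduction.

\begin{proposition}\label{pr:reduce}
If an annular end satisfies (A) or (B), then some subend has a conformal parametrization by $Z_+$ in which $q$ is a constant of modulus one and $u$ is bounded.
\end{proposition}

In case (A), let $\rho$ be a smooth function with $|\rho-\dist_E(\cdot,\del E)|\le1$ and $|\nabla\rho|\le2$. In case (B), let $\rho=|f|$. In this section $\nabla$ denotes the gradient, and $da$, $ds$ are the induced area and length elements.

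\subsection{The Hopf differential}
We begin with a version of Ilmanen's local Gauss--Bonnet estimate \cite{Ilm}.

\begin{lemma}\label{le:ilm}
In case (B), $\int_{R\le\rho\le R+1}|A|^2\,da\le C$ for all $R$.
\end{lemma}

\begin{proof}
We may take $R$ large. Let $\phi=\chi(\rho-R)$, where $0\le\chi\le1$ is a fixed cutoff, equal to $1$ on $[0,1]$ and supported in $(-1,2)$. For almost every $s\in(0,1)$, the set $\{\phi^2\ge s\}$ is a compact planar surface. If it has $m$ boundary circles, its Euler characteristic is at least $-m$, and Fenchel's theorem gives $2\pi m\le\int_{\phi^2=s}(|k_g|+|A|)$. Therefore
\[
-\int_{\phi^2\ge s}K\le\int_{\phi^2=s}(2|k_g|+|A|).
\]
Integrate in $s$, using the coarea formula and $|k_g|\,|\nabla\phi^2|\le|\nabla^2\phi^2|\le C(1+\phi|A|)$. Since $|A|^2=4-2K$, we get $\int\phi^2|A|^2\le C\int_{\operatorname{supp}\phi}(1+\phi|A|)$. The lemma follows from (B) and the Cauchy--Schwarz inequality.
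\end{proof}

Thus in both cases $\int_{\rho\le R}(1+|A|)\,da=o(R^2)$.

\begin{lemma}\label{le:hopf}
Some subend has a conformal coordinate $w=t+i\theta$, with $t\ge0$ and $\theta\in\R/2\pi\Z$, in which $q=ce^{-kw}$ for a constant $c\ne0$ and an integer $k\ge0$.
\end{lemma}

\begin{proof}
Fix $R_0>1+\max_{\del E}\rho$. For a regular value $R>R_0$, let $\Omega_R$ be the component of $\{\rho\le R\}$ which contains $\del E$. Its complement consists of finitely many discs and one unbounded component $E_R$. Define
\[
\phi_R=\min\left\{1,\frac{\log(R/\rho)}{\log(R/R_0)}\right\}
\]
on $\Omega_R$, and $\phi_R=0$ elsewhere. By the area bound, its Dirichlet energy is $\mathcal E_R=o(1/\log R)$. Hence $E$ is conformally a half-infinite cylinder, with coordinate $w=t+i\theta$.

Let $T(R)=\inf_{E_R}t$, and let $\bar\phi(s)$ be the mean of $\phi_R$ on the circle $t=s$. Every such circle with $s>T(R)$ contains a zero of $\phi_R$. So $\bar\phi(s)^2\le C\mathcal E_R$ for some $s\in(T(R),T(R)+1)$. Since $\bar\phi(0)=1$, we also have $(1-\bar\phi(s))^2\le Cs\,\mathcal E_R$. Thus $1\le C(T(R)+1)\mathcal E_R$, and so $T(R)/\log R\to\infty$.

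Fix $\epsilon>0$ and let $T$ be large. By the coarea formula there is a regular value $R\in[e^{\epsilon T},2e^{\epsilon T}]$ with $\int_{\rho=R}(1+|A|)\,ds\le CR$. As $T(R)>T$, the set $\{t\le T\}$ lies in the union of $\Omega_R$ and its complementary discs. On each of these discs $D$ we use the isoperimetric inequality of Carleman and Beckenbach--Rad\'o \cite{BR}, which states that for holomorphic $q$
\[
4\pi\int_D|q|\,dt\,d\theta\le\Big(\int_{\del D}|q|^{1/2}|dw|\Big)^2 .
\]
Since $|q|e^{-2u}\le|A|$, we obtain $\int_{t\le T}|q|\,dt\,d\theta\le CR^2\le Ce^{2\epsilon T}$. Hence the Fourier series of $q$ contains no term $e^{jw}$ with $j>0$. This means that $Q$ has at most a double pole at the puncture. Moreover $Q\not\equiv0$, since a complete noncompact end cannot have $K\equiv1$. The lemma now follows from the normal form of a meromorphic quadratic differential with a pole of order at most two \cite[\S6]{Str}.
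\end{proof}

From now on $e^{2u}|dw|^2$ is the metric in this coordinate. We write $|\nabla u|_g=e^{-u}|\nabla u|$, where $|\nabla u|$ is the flat norm.

\subsection{Ends with bounded curvature}

\begin{lemma}\label{le:koebe}
If $|A|\le\Lambda$ on an intrinsic ball $B_\delta(p)$ disjoint from the boundary, then $u(p)\ge-C$ and $|\nabla u|_g(p)\le C$, where $C=C(\Lambda,\delta)$.
\end{lemma}

\begin{proof}
A neighbourhood of $p$ of definite size is a graph with uniformly bounded derivatives. So there is a conformal embedding of the unit disc in $E$, centred at $p$, for which the metric $e^{2v}|d\zeta|^2$ satisfies $|v(0)|+|\nabla v(0)|\le C$. The function $w(\zeta)$ is univalent, and its image contains no disc of radius greater than $\pi$. The theorems of Koebe and Bieberbach give $|w_\zeta(0)|\le4\pi$ and $|w_{\zeta\zeta}(0)|\le4|w_\zeta(0)|$. Now use $u=v-\log|w_\zeta|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:reduce} in case (A)]
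On a subend we have $u\ge-C$ and $|\nabla u|_g\le C$. Suppose that $k>0$, or that $u$ is not bounded above. By (\ref{eq:gauss}), there is then a divergent sequence $p_j$ such that $K\to1$ uniformly on $B_4(p_j)$. These balls contain minimizing geodesics of length $4>\pi$, contrary to the Bonnet--Myers theorem. So $k=0$ and $u$ is bounded, and we set $z=|c|^{1/2}w$.
\end{proof}

\subsection{Ends with uniformly linear area growth}
Here the main tool is the Pohozaev identity. Set
\[
P=e^{2u}+|q|^2e^{-2u},\qquad \beta=4u_w^2\,dw-P\,d\bar w .
\]
Then $P\,dt\,d\theta=\frac12|A|^2da$, and (\ref{eq:gauss}) gives
\begin{equation}\label{eq:poh1}
d\beta=-2ik\,|q|^2e^{-2u}\,dt\wedge d\theta .
\end{equation}
When $k=0$ we pass to the coordinate $z=|c|^{1/2}w$, in which $P=2\cosh2u$. Applying Stokes' theorem to $(z-z_0)\beta$ on a topological disc $D$ gives
\begin{equation}\label{eq:poh2}
2\int_DP\le\int_{\del D}|z-z_0|\left(|\nabla u|^2+P\right)|dz| .
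\end{equation}
The next lemma is a variant of the blow-up analysis in \cite{JWYZ}.

\begin{lemma}\label{le:local}
If $u$ solves (\ref{eq:sg}) on the disc $\{|z|<\delta\}$ and $\int P\le\Lambda$, then $|u(0)|\le C(\Lambda,\delta)$.
\end{lemma}

\begin{proof}
We use the inequality of Brezis and Merle \cite{BM}: if $\Delta v=h$ on a disc and $v$ vanishes on the boundary, then $\int\exp(2\pi|v|/\|h\|_{L^1})\le C$. It implies that $e^{|v|}\in L^p_{loc}$ for all $p<\infty$ whenever $\Delta v\in L^1$.

Suppose that $|u_n(0)|\to\infty$. Both $u_n$ and $\Delta u_n$ are bounded in $L^1$. So we may assume that $u_n\to u$ in $L^1_{loc}$ and that $P_n$ converges to a measure. By the inequality above, $u_n$ is locally bounded, and hence converges smoothly, away from the finitely many atoms of mass at least $1$. The origin is therefore an atom, of mass $M\ge1$. Near it, $P=2\cosh 2u\in L^1$ and
\[
u=-\frac m{2\pi}\log|z|+v,\qquad -\Delta v=e^{2u}-e^{-2u},\qquad |m|\le M .
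\]
Changing the sign of $u$ if necessary, assume that $m\ge0$. Then $e^{-2u}\le e^{2|v|}\in L^2$, so $v$ is bounded below near $0$. Since $e^{2u}\in L^1$, this forces $m<2\pi$. Therefore $P\in L^p$ for some $p>1$, and $\nabla v\in L^2$.

Choose radii $r\to0$ along which $r\int_{|z|=r}(|\nabla v|^2+P)\to0$. Apply (\ref{eq:poh2}) to $u_n$ on $\{|z|<r\}$, and let $n\to\infty$ and then $r\to0$. We get $2M\le m^2/2\pi\le M$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:reduce} in case (B)]
Recall the $\epsilon$-regularity estimate, cf.\ \cite{CS}: there is an $\epsilon_0>0$ such that if $\delta\le1$ and $\int_{B_{2\delta}(p)}|A|^2\le\epsilon_0$ on a CMC surface, then $|A|\le C/\delta$ on $B_\delta(p)$. Divide the shell $\{j\le\rho\le j+1\}$ into a fixed large number of thinner shells. By Lemma~\ref{le:ilm}, one of them has $\int|A|^2\le\epsilon_0$. So for every large integer $j$, the coarea formula gives a regular value $s_j\in(j,j+1)$ such that $\Gamma_j=\{\rho=s_j\}$ has length at most $C$ and $|A|\le C$ on a neighbourhood of $\Gamma_j$ of definite size. By Lemma~\ref{le:koebe},
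\begin{equation}\label{eq:good}
u\ge-C,\qquad |\nabla u|_g\le C
\end{equation}
on a smaller neighbourhood of definite size. In particular, $u$ has bounded oscillation on each component of $\Gamma_j$.

Each $\Gamma_j$ separates the boundary from infinity, so it has a noncontractible component. On any such component $\gamma$ we have $\int_\gamma e^{-u}ds\ge2\pi$, so $u\le C$ there. It follows that $\gamma$ has bounded flat length, and that $|u|+|\nabla u|\le C$ on its flat $\delta$-neighbourhood, for some fixed $\delta>0$.

Suppose that $k>0$. Integrating (\ref{eq:poh1}) between a fixed circle and these curves shows that $\int|q|^2e^{-2u}<\infty$. Integrating (\ref{eq:gauss}) over the same regions then shows that the end has finite area. This is absurd, since each $\Gamma_j$ has a neighbourhood of definite area. So $k=0$.

Next let $\gamma$ be a contractible component of $\Gamma_j$, of length $L(\gamma)$, bounding a disc $D$. Lift $D$ to $\C$ and take $z_0\in\gamma$. On $\gamma$ we have $|z-z_0|\le Ce^{-u}L(\gamma)$ and, by (\ref{eq:good}), $|\nabla u|^2+P\le Ce^{2u}$. Hence (\ref{eq:poh2}) gives $\int_DP\le C\,L(\gamma)^2$.

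The noncontractible components of all the $\Gamma_j$ cut a subend into compact annuli. Let $\mathcal A$ be one of these, far out on the end. Remove from it the discs bounded by contractible components of the $\Gamma_j$. What remains is connected and its interior meets no $\Gamma_j$, so it lies in a single shell $\{s_j\le\rho\le s_{j+1}\}$. The maximal removed discs are bounded by components of $\Gamma_j\cup\Gamma_{j+1}$. By Lemma~\ref{le:ilm} and the last paragraph, $\int_{\mathcal A}P\le C$. Lemma~\ref{le:local} now bounds $u$ at all points of $\mathcal A$ at flat distance at least $\delta$ from $\del\mathcal A$. At the other points $u$ has already been bounded.
\end{proof}

\section{Spectral analysis of the Jacobi operator}\label{s:jacobi}

Let $u$ be a bounded solution of (\ref{eq:sg}) on $Z_+$. We write $\phi=\calO_\mu$ if $\phi$ and each of its derivatives are $\calO(e^{-\mu x})$. By elliptic estimates we may assume that $u=\calO_0$. Set
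\[
\omega=\frac{2\pi}\ell,\qquad \mu=\left(n+\tfrac12\right)\omega,\qquad \frac1r=\left(n+\tfrac14\right)\omega,
\]
where $n$ is any integer which is sufficiently large in terms of $\ell$ and $\|u\|_{C^2}$.

\begin{definition}
An \emph{approximate Killing field} of degree $d\ge0$ is a map $\xi:Z_+\to\calV_d$ such that $\xi=\calO_0$, $\nabla\xi=\calO_\mu$, and $\xi_{-d}=\gamma J+\calO_\mu$ for a constant $\gamma\ne0$.
\end{definition}

For such a field $d(\det\xi)=\calO_\mu$. So $\det\xi=a+\calO_\mu$ for a Laurent polynomial $a(\lambda)=-\gamma^2\lambda^{-2d}+\cdots$. We shall construct one for which $a$ has no zeros in $0<|\lambda|\le r$.

\subsection{Decaying Jacobi fields}
The Jacobi operator is, up to a conformal factor, $\Delta+W$ with $W=4\cosh2u$.

\begin{lemma}\label{le:codim}
The bounded solutions of $(\Delta+W)\psi=0$ on $Z_+$ which lie in $e^{-\mu x}L^2$ have codimension at most $4n+2$ among all bounded solutions. If $u$ is a bounded solution on all of $Z$, then a bounded Jacobi field on $Z$ which lies in $e^{-\mu x}L^2$ vanishes.
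\end{lemma}

\begin{proof}
For $\tau\in\R$ and $k\in\Z$ we have $|(i\tau\pm\mu)^2-k^2\omega^2|\ge\omega\mu/2$. So for any potential on $Z$ with $\|W\|_\infty<\omega\mu/2$, the two maps
\[
\Delta+W:\ e^{\pm\mu x}H^2(Z)\longrightarrow e^{\pm\mu x}L^2(Z)
\]
are isomorphisms. This proves the second statement.

For the first, extend $W$ by zero to $x<0$. Let $\chi$ vanish for $x\le\frac12$ and equal $1$ for $x\ge1$. Given a bounded solution $\psi$, let $\phi\in e^{-\mu x}H^2$ solve $(\Delta+W)\phi=(\Delta+W)(\chi\psi)$; the right side has compact support. On $x<0$ the function $\phi$ is harmonic, and its Fourier modes with $|k|>n$ are multiples of $e^{|k|\omega x+ik\omega y}$. The vanishing on $x<0$ of the modes with $|k|\le n$ amounts to $4n+2$ linear conditions on $\psi$. When these hold, $\phi$ also lies in $e^{\mu x}H^2$, as does $\chi\psi$. By uniqueness in that space, $\chi\psi=\phi\in e^{-\mu x}L^2$.
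\end{proof}

We now recall the Jacobi fields of \cite{PS}. There is a unique traceless formal series $\Xi=\sum_{j\ge0}\Xi_j\lambda^j$ with $\Xi_0=J$, $\Xi^2=I$ and $\nabla\Xi=0$. To construct it, note that the coefficient of $\lambda^j$ in $\nabla_z\Xi$ is
\[
\del_z\Xi_j+\tfrac12u_z[\sigma,\Xi_j]+\tfrac12[J,\Xi_{j+1}] .
\]
Requiring this to be a multiple of $J$ determines the part of $\Xi_{j+1}$ orthogonal to $J$, and $\Xi^2=I$ determines the rest. Since $\tr(\Xi\,\nabla\Xi)=0$, the lowest nonzero coefficient of $\nabla_z\Xi$ would also be orthogonal to $J$, so $\nabla_z\Xi=0$. By flatness, the lowest coefficient of $\nabla_{\bar z}\Xi$ then commutes with $J$. It is also orthogonal to $J$, so $\nabla_{\bar z}\Xi=0$.

The entries of $\Xi_j$ are polynomials in $e^{\pm u}$ and the derivatives of $u$, so they are $\calO_0$ on $Z_+$. By uniqueness, $\Xi_j$ is off-diagonal for even $j$ and diagonal for odd $j$. Write $\Xi_{2k-1}=\psi_k\sigma$. Differentiating $\del_{\bar z}\psi_k\,\sigma=\frac12[J^T,\Xi_{2k-2}]$ in $z$ gives
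\[
\del_z\del_{\bar z}\psi_k\,\sigma=-\tfrac14\psi_k\,[J^T,[J,\sigma]]=-\cosh(2u)\,\psi_k\,\sigma ,
\]
so each $\psi_k$ is a bounded Jacobi field.

\begin{lemma}\label{le:exist}
There is an approximate Killing field. If $u$ is a bounded solution on all of $Z$, then $u(z)=v(\Phi_z\xi^0)$ for some $d\ge1$ and some $\xi^0\in\calP_d$ with $\Phi_{i\ell}\xi^0=\xi^0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:codim} and elliptic estimates, some combination $\psi=\sum_{k\le m}c_k\psi_k$ with $c_m\ne0$ is $\calO_\mu$. The series $\eta=\sum_kc_k\lambda^{1-2k}\,\Xi$ is parallel. It begins with $c_mJ\lambda^{-d}$, where $d=2m-1$, and its constant term is $\psi\sigma$. Let $\eta^-$ be the sum of its negative powers of $\lambda$. Then
\[
\nabla\eta^-=-\tfrac12\lambda^{-1}\psi\,[J,\sigma]\,dz-\psi_{\bar z}\,\sigma\,d\bar z=\calO_\mu .
\]
So $\xi=\eta^--(\eta^-)^\dagger$ is an approximate Killing field.

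On all of $Z$ we have $\psi=0$, so $\nabla\xi=0$. The coefficient of $\lambda^{-d}$ in $\nabla_z\xi=0$ gives $p=u_z$. Thus $\xi$ solves (\ref{eq:lax}).
\end{proof}

The second statement is the result of \cite{HKS1}, \cite{HKS2} quoted in the introduction.

\subsection{Small values of the spectral parameter}
For small $|\lambda|$ set
\[
G=e^{u\sigma/2}\begin{pmatrix}1&\lambda u_z\\-\lambda u_z&1\end{pmatrix}\cdot\frac1{\sqrt2}\begin{pmatrix}1&-1\\1&1\end{pmatrix}.
\]
Conjugation by the first factor turns $J$ into $J(0)$, and the second factor removes the terms of order $\lambda^0$. One finds
\begin{equation}\label{eq:wkb}
G^{-1}\alpha G+G^{-1}dG=\tfrac12\lambda^{-1}\sigma\,dz+\calO(|\lambda|).
\end{equation}
The error term and the norms of $G^{\pm1}$ are controlled by $\|u\|_{C^2}$ alone. In particular, if $|\lambda|=r$ and $n$ is large, every solution of $\nabla\eta=0$ satisfies
\begin{equation}\label{eq:growth}
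|\eta(x,0)|\le Ce^{\mu_1|x|}\,|\eta(0,0)|,\qquad \mu_1=\left(n+\tfrac38\right)\omega<\mu .
\end{equation}

\begin{lemma}\label{le:root}
Fix $\lambda$ with $0<|\lambda|\le r$. Let $\eta:Z_+\to\mathfrak{sl}_2(\C)$ satisfy $\eta=\calO_0$ and $\nabla\eta=\calO_\mu$, and suppose that $\det\eta\to0$ as $x\to\infty$. Then $\eta=\calO_\mu$.
\end{lemma}

\begin{proof}
Below, $C$ depends only on $\ell$ and $\|u\|_{C^2}$, while $C'$ may also depend on $\eta$, $\lambda$ and $n$. Put $\kappa=1/\lambda$ and
\[
G^{-1}\eta G=\begin{pmatrix}\eta_0&\eta_+\\ \eta_-&-\eta_0\end{pmatrix}.
\]
By (\ref{eq:wkb}),
\begin{equation}\label{eq:pm}
d\eta_\pm\pm\kappa\,\eta_\pm\,dz=h_\pm,\qquad |h_\pm|\le C|\lambda|\,|\eta|+C'e^{-\mu x}.
\end{equation}
For $M\ge1$ use the weight $m(x)=\min\{e^{\mu x},M\}$ and the norm $\|\phi\|=\sup m|\phi|$. We claim that, with constants independent of $M$,
\begin{equation}\label{eq:claim}
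\|\eta_\pm\|\le C|\lambda|\,\|\eta\|+C' .
\end{equation}

If $\dist(\kappa,\omega\Z)\ge\omega/8$, then the Green functions of $\del_y\pm i\kappa$ on $\R/\ell\Z$ are bounded independently of $\kappa$. The claim then follows from the $y$-component of (\ref{eq:pm}).

Otherwise $\kappa$ is within $\omega/8$ of some $k\omega$. Since $|\kappa|\ge(n+\frac14)\omega$, we have $|k|\ge n+1$, and so $|\Re\kappa|\ge\mu+\frac38\omega$. Now use the $x$-component of (\ref{eq:pm}). Integrate the equation whose homogeneous solutions decay from $x=0$. Integrate the other one from $x=\infty$, which is allowed because $\eta$ is bounded. Since $m(s)\le m(x)\le m(s)e^{\mu(x-s)}$ for $s\le x$, we again obtain (\ref{eq:claim}).

To estimate $\eta_0$, integrate $d\det\eta=-\tr(\eta\,\nabla\eta)$ from infinity. This gives
\[
|\det\eta|\le C'\|\eta\|\,m^{-1}e^{-\mu x}\le C'\|\eta\|\,m^{-2}.
\]
As $\eta_0^2=-\det\eta-\eta_+\eta_-$, we conclude that
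\[
\|\eta\|\le C|\lambda|\,\|\eta\|+C'+C'\|\eta\|^{1/2}.
\]
For large $n$ we have $C|\lambda|\le Cr\le\frac12$, so $\|\eta\|$ is bounded independently of $M$. Hence $\eta=\calO(e^{-\mu x})$. The derivatives are estimated using $\nabla\eta=\calO_\mu$.
\end{proof}

\subsection{Lowering the degree}

\begin{proposition}\label{pr:min}
There is an approximate Killing field of degree $d\ge1$ for which $a=\lim\det\xi$ has no zeros in $0<|\lambda|\le r$.
\end{proposition}

\begin{proof}
Let $\xi$ be an approximate Killing field of least degree $d$, and suppose that $a(\lambda_0)=0$ with $0<|\lambda_0|\le r<1$. By Lemma~\ref{le:root}, $\xi(\lambda_0)=\calO_\mu$.

An element of $\calV_d$ which vanishes at $\lambda_0$ vanishes at all four points $\pm\lambda_0$, $\pm1/\bar\lambda_0$. So the kernel of evaluation at $\lambda_0$ is $\pi_0\calV_{d-2}$, where
\[
\pi_0(\lambda)=(\lambda^2-\lambda_0^2)(\lambda^{-2}-\bar\lambda_0^2)
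\]
and $\calV_{d-2}=0$ if $d<2$. Projecting linearly onto this kernel gives $\xi=\pi_0\tilde\xi+\calO_\mu$ with $\tilde\xi\in\calV_{d-2}$. Since $\gamma\ne0$, we must have $d\ge2$. Then $\pi_0\nabla\tilde\xi=\calO_\mu$, so $\nabla\tilde\xi=\calO_\mu$, and $\tilde\xi_{2-d}=-\lambda_0^{-2}\gamma J+\calO_\mu$. This contradicts the minimality of $d$.

If $d=0$, we multiply $\xi$ by $\lambda+\lambda^{-1}$, which only adds zeros on the unit circle.
\end{proof}

\section{CMC cylinders asymptotic to an end}\label{s:shadow}

Let $\xi$ be given by Proposition~\ref{pr:min}. After changing $\xi_{\pm d}$ by $\calO_\mu$, we may assume that $\xi_{-d}=\gamma J(u)$. Then $\xi$ takes values in a compact subset of $\calP_d$, and $v(\xi)=u$. The coefficient of $\lambda^{-d}$ in $\nabla_z\xi=\calO_\mu$ gives $p=u_z+\calO_\mu$. Hence $\xi$ solves (\ref{eq:lax}) up to an error $\calO_\mu$. We measure distances in $\calP_d$ using $\gamma$, $v$ and the remaining coefficients as coordinates.

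Let $\Omega\subset\calP_d$ be the compact set of limit points of $\xi$ as $x\to\infty$. If $\xi(z_j)\to\xi^0\in\Omega$ with $x_j\to\infty$, then $\xi(z_j+z)\to\Phi_z\xi^0$ locally uniformly, by Gronwall's inequality. So $\det\xi^0=a$, and $v(\Phi_z\xi^0)$ is a limit of translates of $u$. It therefore has the same $C^2$ bound as $u$, and (\ref{eq:growth}) holds for it for all $x\in\R$.

\subsection{The linearized flow}
The next estimate shows that the separation of orbits is governed by the frame on the single circle $|\lambda|=r$.

\begin{proposition}\label{pr:linear}
There is a constant $C$ such that $\|D\Phi_x(\xi^0)\|\le Ce^{\mu_1|x|}$ for all $\xi^0\in\Omega$ and $x\in\R$.
\end{proposition}

\begin{proof}
Vary $\xi^0$ in $\calP_d$, and denote the variation by a dot. In this proof $\xi=\Phi_z\xi^0=F^{-1}\xi^0F$ is the exact orbit, and $J=J(v(\xi))$. Put $R=F^{-1}\dot F=\sum_jR_j\lambda^j$. Then $R=0$ at $z=0$, and
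\begin{equation}\label{eq:var}
\nabla R=\dot\alpha,\qquad \dot\xi=F^{-1}\dot\xi^0F+[\xi,R].
\end{equation}
Also $R_{-j}=-R_j^*$, and $R_0$ is diagonal and imaginary.

Since $\lambda^{2d}a$ has no zeros on the disc $D=\{|\lambda|\le r\}$, the normalized field
\[
e=\lambda^d\xi\big/\sqrt{-\lambda^{2d}\det\xi}
\]
is holomorphic on $D$, for this orbit and for all nearby ones. Here the root equals $\gamma$ at $\lambda=0$. We have $e^2=I$, $\nabla e=0$, and $e=J$ at $\lambda=0$. Let $e^0$ be the value of $e$ at $z=0$, and put
\[
Y=F^{-1}\left(\tfrac12e^0\dot e^0\right)F,\qquad S=Y+R .
\]
Since $e^0$ and $\dot e^0$ anticommute, $[e,Y]=F^{-1}\dot e^0F$. Therefore $\dot e=[e,S]$, and so
\[
S=\tfrac12e\dot e+\phi\,e,\qquad \phi=\tfrac12\tr(eS).
\]
Now $\phi=0$ at $z=0$, and $d\phi=\frac12\tr(e\dot\alpha)$. The only possible pole of this form on $D$ is $\frac14\lambda^{-1}\tr(J\dot J)\,dz$, and it vanishes because $J\dot J=-\dot v\,\sigma$. Thus $\phi$ and $S$ are holomorphic on all of $D$. Moreover, the diagonal part of $S$ at $\lambda=0$ is $-\frac12\dot v\,\sigma$, which is real.

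Expand $Y=\sum_jY_j\lambda^j$ on $D\setminus\{0\}$. We have shown that $R_j=-Y_j$ for $j<0$, and that $R_0$ is the skew-Hermitian diagonal part of $-Y_0$. By Cauchy's estimates and $R_{-j}=-R_j^*$,
\[
|R_j|\le r^{|j|}\sup_{|\lambda|=r}|Y|\qquad\text{for all } j\in\Z .
\]
Since $Y$ is parallel, (\ref{eq:growth}) bounds this supremum at $z=x$ by $Ce^{\mu_1|x|}|\dot\xi^0|$. The same bound follows for $R$ on $|\lambda|=1$. There $F$ is unitary, so (\ref{eq:var}) completes the proof.
\end{proof}

\subsection{Shadowing}

\begin{proposition}\label{pr:shadow}
There is a point $\hat\xi^0\in\calP_d$ with $\Phi_{i\ell}\hat\xi^0=\hat\xi^0$ such that $\hat u(z)=v(\Phi_z\hat\xi^0)$ satisfies $u-\hat u=\calO_\mu$.
\end{proposition}

\begin{proof}
Fix $\mu_2\in(\mu_1,\mu)$. By Proposition~\ref{pr:linear}, we can choose $L>0$ and then $\delta>0$ so that $\Phi_{-L}$ has Lipschitz constant at most $e^{\mu_2L}$ on every ball of radius $2\delta$ centred in $\Omega$. Let $p_k=\xi(kL,0)$. Then $\dist(p_k,\Omega)\to0$, and Gronwall's inequality gives
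\[
|\Phi_{-L}\,p_{k+1}-p_k|\le C_1e^{-\mu kL}.
\]
Put $C_2=C_1/(1-e^{(\mu_2-\mu)L})$. Choose $k_0$ so that $\dist(p_k,\Omega)<\delta$ and $C_2e^{-\mu kL}<\delta$ for $k\ge k_0$. Downward induction on $k$ gives
\[
|\Phi_{(k-m)L}\,p_m-p_k|\le C_2e^{-\mu kL},\qquad k_0\le k\le m .
\]
The points $\Phi_{-mL}\,p_m$ lie in a compact subset of $\calP_d$. Let $\hat\xi^0$ be one of their limit points. Then $|\Phi_{kL}\hat\xi^0-p_k|\le C_2e^{-\mu kL}$ for all $k\ge k_0$. By Gronwall's inequality again,
\begin{equation}\label{eq:strip}
\Phi_z\hat\xi^0-\xi(z)=\calO(e^{-\mu x})\qquad\text{for } x\ge0,\quad 0\le y\le\ell .
\end{equation}

It remains to prove periodicity. Since $\xi$ is periodic, (\ref{eq:strip}) shows that the distance $\epsilon_k$ between $\Phi_{kL+i\ell}\hat\xi^0$ and $\Phi_{kL}\hat\xi^0$ is $\calO(e^{-\mu kL})$. On the other hand, $\epsilon_k\le e^{\mu_2L}\epsilon_{k+1}$ for all large $k$. As $\mu_2<\mu$, this forces $\epsilon_k=0$, and hence $\Phi_{i\ell}\hat\xi^0=\hat\xi^0$. Finally, $u-\hat u=\calO(e^{-\mu x})$ by (\ref{eq:strip}), and elliptic estimates give the same bound for its derivatives.
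\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{th:ends}]
Proposition~\ref{pr:reduce} provides the parametrization. It suffices to treat $\mu=(n+\frac12)\omega$ with $n$ large. Let $\hat u$ be given by Proposition~\ref{pr:shadow}. Let $\hat F$ be its frame and $\hat f$ the immersion (\ref{eq:sym}), with the same $\lambda_*$ as $f$.

We work on the half-strip $x\ge0$, $0\le y\le2\ell$. At $\lambda_*$ the frames are unitary, so
\[
d(F\hat F^{-1})=F(\alpha-\hat\alpha)\hat F^{-1}=\calO_\mu .
\]
Thus $F\hat F^{-1}$ converges at this rate to a constant in $\mathrm{SU}(2)$. By the formula for $df$ in (\ref{eq:sym}), after applying a rigid motion to $\hat f$ we have $f-\hat f=\calO_\mu$ on the half-strip.

Since $\hat u$ is periodic, $\hat f(z+i\ell)=T\hat f(z)$ for an orientation preserving rigid motion $T$. Since $f$ is periodic, $T\hat f-\hat f=\calO_\mu$. The singular values of $d\hat f$ are bounded below, so the linear part of $T$ is the identity. Then its translation part vanishes too. Hence $f_\mu=\hat f$ is a cylinder of finite type, which proves (i). Statement (ii) follows from (i) and Proposition~\ref{pr:drift}.
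\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:top}]
By Theorem~\ref{th:ends}, each end is conformally a punctured disc and lies within a bounded distance of a ray. Also $Q$ has a pole of order exactly two at each puncture. A meromorphic quadratic differential in genus $g$ has degree $4g-4$, which gives the number of umbilics. This number would be negative for $g=0$, $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cyl}]
Suppose that each end satisfies (A) or (B). Then the surface is conformally $\C^*$ and $Q$ has double poles at both punctures. So $Q$ is constant in a global coordinate on some $Z$, and we may take $|q|=1$. This coordinate agrees with those of Proposition~\ref{pr:reduce} up to sign and translation, so $u$ is bounded. By Lemma~\ref{le:exist}, the cylinder is of finite type.

Conversely, the ends of a finite type cylinder satisfy (A). By Proposition~\ref{pr:drift} such a cylinder is cylindrically bounded, and it is proper exactly when $b\ne0$. In that case its area per unit length is bounded, because $u$ is bounded.
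\end{proof}

\subsection{A cylinder with unbounded curvature}
We use the Bianchi--B\"acklund transformation \cite{SW}, written as dressing by a simple factor \cite{KSS}. Let $f$ be given by (\ref{eq:sym}) with $\lambda_*=1$. Let $0<\epsilon\le\frac12$, and let $\psi=(\psi_1,\psi_2)\ne0$ solve $d\psi+\alpha\psi=0$ at $\lambda=\epsilon$. Denote by $\Pi$ the orthogonal projection onto the line spanned by $(\psi_1,\epsilon\psi_2)$, and set
\[
h=I-\Pi+\frac{\lambda^2-\epsilon^2}{1-\epsilon^2\lambda^2}\,\Pi,\qquad \Lambda=\operatorname{diag}(\lambda^{1/2},\lambda^{-1/2}).
\]
Write $h|_{\lambda=0}=TB$, with $T$ unitary and $B$ upper triangular with positive diagonal. Then $F\Lambda h^{-1}T\Lambda^{-1}$ is, up to a left factor independent of $z$, the frame of a new solution $\hat u$, with $e^{\hat u-u}=B_{11}/B_{22}$. Explicitly, this solution and its immersion are
\begin{equation}\label{eq:bb}
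\begin{gathered}
e^{\hat u-u}=\frac{|\psi_2|^2+\epsilon^2|\psi_1|^2}{|\psi_1|^2+\epsilon^2|\psi_2|^2},\\
\hat f=f+\frac{1+\epsilon^2}{1-\epsilon^2}\,F\,i(2\Pi-I)F^{-1},\qquad \hat N=FT\,i\sigma\,T^{-1}F^{-1}.
\end{gathered}
\end{equation}

Suppose that $f$ is defined on $Z$ and that the monodromy $F(i\ell,\epsilon)$ is $\pm I$. Then $\Pi$ is periodic, so $\hat f$ is also defined on $Z$. For $\lambda^2\ne\epsilon^{\pm2}$ the new monodromy is conjugate to the old one. We also use the parallel surface $\hat f+\hat N$. It is CMC, with the same $q$, with conformal factor $-\hat u$, and with conjugate monodromy.

\begin{proof}[Proof of Proposition~\ref{pr:example}]
Start with the round cylinder $f_0$, for which $u_0=0$ and $\ell=\pi$. Its monodromy is $\exp(\frac{i\pi}2(\lambda+\lambda^{-1})J(0))$, and this is $\pm I$ at the points $\epsilon_m=m-\sqrt{m^2-1}\to0$. Suppose that we have constructed $f_n:Z\to\R^3$, with $u_n$ bounded and with monodromy $\pm I$ at all but finitely many $\epsilon_m$. Apply (\ref{eq:bb}) to $f_n$, with $\epsilon=\epsilon_m$ small and with $\psi=(0,1)$ at a real point $z=x_n$. Put
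\[
f_{n+1}=\hat f+\hat N,\qquad u_{n+1}=-\hat u .
\]
By (\ref{eq:bb}),
\[
|f_{n+1}-f_n|\le3,\qquad |u_{n+1}+u_n|\le2\log\frac1\epsilon,\qquad u_{n+1}(x_n)=-u_n(x_n)-2\log\frac1\epsilon .
\]

The constants in the next estimates depend on $u_n$, but not on $x_n$ or $\epsilon$. Let $\tau$ be the ratio of the two components of $G^{-1}\psi$. By (\ref{eq:wkb}),
\[
d\tau=-\epsilon^{-1}\tau\,dz+\calO(\epsilon)(1+|\tau|^2).
\]
At $z=x_n$ we have $|\tau|=1+\calO(\epsilon)$, and so the same holds on the whole circle $x=x_n$. Integrating in $x$, we find that $\tau=\calO(\epsilon)$ for $x\ge x_n+1$ and $1/\tau=\calO(\epsilon)$ for $x\le x_n-1$. In both regions $|\psi_1/\psi_2|=e^{u_n}(1+\calO(\epsilon))$. Then $2\Pi-I=\sigma+\calO(\epsilon)$, and the first column of $T$ is within $\calO(\epsilon)$ of the second coordinate axis. So (\ref{eq:bb}) gives
\[
|u_{n+1}-u_n|+|f_{n+1}-f_n|=\calO(\epsilon)\qquad\text{for } |x-x_n|\ge1 .
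\]
First choose $\epsilon$ so small that this quantity is at most $2^{-n}$ and that $u_{n+1}(x_n)\le-n$. Then choose $x_n\ge x_{n-1}+3$ (with $x_{-1}=0$) so large that
\[
x_n\ge2^n\epsilon^{-4}\sup e^{2|u_n|}\ge2^n\sup e^{2u_{n+1}} .
\]

The bands $|x-x_n|<1$ are disjoint. Hence $u_n\to u$ and $f_n\to f$ locally uniformly, and therefore smoothly, and $|f-f_0|\le5$. So $f$ is a proper, cylindrically bounded CMC immersion. Outside the bands $|u|\le2$, and the $n^{\rm th}$ band has area at most $C2^{-n}x_n$. Thus the area of $\{|x|\le R\}$ is $\calO(R)$. Finally $u(x_n)\to-\infty$, so $|A|^2=2+2e^{-4u}$ is unbounded.
\end{proof}

\medskip

Several questions remain open. We do not know whether a proper, cylindrically bounded end with bounded curvature must satisfy (B). We have also not studied the global structure of the solution set of (\ref{eq:closing}), for instance which of its components contain Delaunay surfaces. Finally, Theorem~\ref{th:ends} identifies the asymptotic models on which a moduli space theory for immersed CMC surfaces, parallel to \cite{KMP}, would be built. The next step is to develop the Fredholm theory of the Jacobi operator on these models.

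\end{document}
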